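\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\D{{\mathbb D}}
\def\cH{{\mathcal H}}
\def\cQ{{\mathcal Q}}
\def\tr{\operatorname{tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\parindent 0pt
\parskip 4pt

\title{\textbf{A Sobolev embedding theorem for the laws of Wiener functionals}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} We determine how much regularity and how much non-degeneracy an $\R^d$-valued Wiener functional needs in order to have a bounded continuous density. If the inverse Malliavin matrix has all moments, membership in $\D^{1+s,p}$, $1<p<\infty$, is enough if and only if $sp>d$. Thus square integrable derivatives suffice in every dimension. If the first two derivatives have all moments, a moment of order $q>(d+1)/2$ of the inverse Malliavin determinant is enough, and this threshold is optimal. Both results come from a representation of densities and conditional expectations as sums over roots on a random $d$-dimensional sphere. Under the usual assumptions this representation has finite variance, unlike the one based on the Riesz transform. It also identifies the set where the density is positive.

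\section{Introduction}

Let $F$ be a Wiener functional with values in $\R^d$ and Malliavin matrix $\sigma_F$. Malliavin and Thalmaier \cite{MT} wrote its density in the form
\begin{equation}\label{MT}
p_F(x)=-\sum_{i=1}^d\E\big(\partial_iQ_d(F-x)H_i\big),
\end{equation}
where $Q_d$ is the fundamental solution of the Laplacian and the $H_i$ are the weights produced by one integration by parts. Shigekawa \cite{Sh}, and then Bally and Caramellino \cite{BC} by estimating the kernel in (\ref{MT}), showed that $p_F$ is bounded and H\"older continuous when these weights have a moment of order $p>d$. This covers the functionals $F\in\D^{2,\infty-}$ with $(\det\sigma_F)^{-1}\in L^{\infty-}$, where $\infty-$ stands for the intersection over all finite exponents. Zhang \cite{Z} recently extended the argument to the fractional spaces of Watanabe \cite{W} and replaced $\D^{2,\infty-}$ by $\D^{1+s,\infty-}$, $s>0$. The abstract criterion in \cite{Z} requires $0<s\le1$ and $sp>d$.

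All these results use moments of order larger than $d$. More derivatives do not supply such moments, because the Wiener space has no Sobolev embedding: $\D^{k,p}$ is never contained in $L^{p'}$ with $p'>p$. Our main result is that, as far as the law of $F$ is concerned, the embedding does hold, and the relevant dimension is that of the target. For all $1<p<\infty$ and $s>0$, the implication
\[
F\in\D^{1+s,p}(\R^d),\quad |\sigma_F^{-1}|\in L^{\infty-}
\quad\Longrightarrow\quad p_F\mbox{ is bounded and H\"older continuous}
\]
is true if and only if $sp>d$ (Theorem \ref{main} and Proposition \ref{opt}). For instance $F\in\D^{k,2}$ with $k>1+d/2$ is enough, a condition which can be read from the chaos expansion. When $p\ge\max(s,1+d/s)$ we obtain every H\"older exponent below the Sobolev exponent $s-d/p$, and no larger exponent is possible.

The second question is how much non-degeneracy is needed. The weights $H_i$ contain the factor $\sigma_F^{-1}$, so the criterion of \cite{Sh,BC} calls for negative moments of order larger than $d$. We show that the true threshold is about half of this. For $F\in\D^{1+s,\infty-}$ with $s\ge1$,
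\[
(\det\sigma_F)^{-1}\in L^q\quad\Longrightarrow\quad p_F\in C^\alpha\quad\mbox{for }0<\alpha<\min\Big(s,\ q-\frac{d+1}2\Big),
\]
and $(d+1)/2$ cannot be lowered (Theorem \ref{det} and Proposition \ref{opt}). For smooth $F$ and any $q>0$ we also prove that $p_F\in L^m$ for $m<1+2q$, whatever the dimension (Theorem \ref{level}). For analytic maps of finitely many variables this last exponent was found by Glazer, Hendel and Sodin \cite{GHS}. See Kosov \cite{Ko} for estimates obtained by integration by parts under weak non-degeneracy.

Our instrument is a replacement for (\ref{MT}). Take $d+1$ independent copies $W_0,\dots,W_d$ of the noise. For $\theta$ in the unit sphere $S$ of $\R^{d+1}$ put $W_\theta=\sum_i\theta_iW_i$, which is again a copy of the noise. We prove that
\begin{equation}\label{rep}
p_F(x)\,\E(G\mid F=x)=\E\sum_{\theta\in S:\ F(W_\theta)=x}w(\theta)\,G(W_\theta),
\end{equation}
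where the weight $w$ is explicit, non-negative, and involves first derivatives only. For $d\ge2$ the variable in (\ref{MT}) has in general infinite variance, which led Kohatsu-Higa and Yasuda \cite{KY} to truncate it. Under the assumptions of \cite{BC}, the sum in (\ref{rep}) has all moments, even after taking the supremum over $x$.

The same construction describes the set $\{p_F>0\}$. In dimension one this set is the interior of the support, by a theorem of Fang \cite{Fa}. That statement fails for $d\ge2$ \cite{N}, and substitutes were given in terms of capacities by Hirsch and Song \cite{HS} and in terms of a semi-distance in \cite{BC}. We bound $p_F(x)$ from above and from below by powers of the probability that $\theta\mapsto F(W_\theta)$ takes the value $x$ (Theorem \ref{pos}). Fang's theorem then follows from the intermediate value theorem.

Several ingredients are borrowed. The circle $W_0\cos t+W_1\sin t$ is the device of Maurey and Pisier \cite{Pi}, and Kane \cite{Ka} counted sign changes on it to bound the Gaussian surface area of polynomial level sets. Formula (\ref{rep}) is of Kac--Rice type \cite{AAL} and is related to the Gaussian kinematic formula \cite{Ta,TV}. Counting roots through polynomial approximation is Yomdin's method \cite{YC}, used for Sobolev functions in \cite{BKK}. We combine it with the adaptive partitions of Birman and Solomyak \cite{BS} and with a theorem of Kurdyka and Parusi\'nski \cite{KP}. It is this use of real algebraic geometry that gives access to the range $p\le d$.

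Section \ref{s2} contains the deterministic estimates on the sphere. Section \ref{s3} attaches a random map on the sphere to a Wiener functional, and Section \ref{s4} draws the consequences for densities and proves their optimality.

\section{Sobolev maps on the sphere and sums over their roots}\label{s2}

\subsection{Notation and basic objects}

We fix $1<p<\infty$ and $s>0$ with
\[
\gamma:=s-d/p>0 .
\]
The Bessel potential spaces are denoted by $H^{\nu,p}$, and Lebesgue or surface measure by $|\cdot|$. H\"older exponents $\alpha,\beta$ are always positive and not integers. The space $C^\alpha$ consists of the functions with bounded derivatives up to order $[\alpha]$, the last ones being uniformly H\"older continuous of exponent $\alpha-[\alpha]$. We write $\ell(M)$ for the least singular value of a square matrix $M$. The positive constants $c,C$ may change from line to line.

Let $\cH$ be a separable Hilbert space. In this section we are given
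\[
f\in H^{1+s,p}(S;\R^d),\qquad u\in H^{s,p}(S;\cH^d),\qquad A:=1+\|f\|_{H^{1+s,p}}+\|u\|_{H^{s,p}} .
\]
Since $S$ has dimension $d$, the Sobolev embedding gives
\begin{equation}\label{emb}
\|f\|_{C^{1+\beta}}+\|u\|_{C^\beta}\le CA\qquad\mbox{for }\beta<\gamma .
\end{equation}
For $u$ one applies the scalar embedding to $\langle u,h\rangle$ with $|h|=1$.

We regard $u(\theta)$ as a linear map from $\cH$ to $\R^d$, and $\nabla f(\theta)$ as a $d\times(d+1)$ matrix which vanishes on $\theta$. The expressions $\ell(\nabla f)$, $|\det\nabla f|$ and $(\nabla f)^{-1}$ refer to its restriction to the tangent space. We put
\[
\sigma=uu^*,\qquad \tau=\nabla f\,\nabla f^*,\qquad J=\sqrt{\det\sigma},\qquad \lambda=\ell(\sigma^{1/2}).
\]
Note that
\begin{equation}\label{Jl}
\lambda^d\le J\le\lambda|u|^{d-1}.
\end{equation}
Let $\Xi$ be a $d\times d$ matrix with independent standard normal entries. We fix a smooth compactly supported function $\chi\ge0$ on $\R$, which vanishes on $[3d,\infty)$ and satisfies
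\begin{equation}\label{norm}
|S|\ \E\Big(\chi\big(\tr(\Xi\Xi^*+(\Xi\Xi^*)^{-1})\big)\,|\det\Xi|\Big)=1 .
\end{equation}
This is possible because the trace is close to $2d$ when $\Xi$ is close to the identity. The weight in (\ref{rep}) is
\[
w=\frac{\chi(T)}J,\qquad T=\tr(\sigma^{-1}\tau+\tau^{-1}\sigma),
\]
with $w=0$ where $\sigma$ or $\tau$ is singular. By the choice of $\chi$,
\begin{equation}\label{comp}
(3d)^{-1}\sigma\le\tau\le3d\,\sigma\qquad\mbox{wherever }w\ne0 .
\end{equation}
For a function $g$ on $S$ we define, whenever the sum converges absolutely,
\[
K_g(x)=\sum_{\theta\in S:\ f(\theta)=x}w(\theta)g(\theta),\qquad x\in\R^d .
\]

\subsection{Estimate of the number of roots}

We use the following theorem of Kurdyka and Parusi\'nski \cite[Section 1]{KP}. There is $M=M(d)\ge1$ such that every semialgebraic subset of $\R^d\times\R^n$ is a finite union of semialgebraic sets $B$ with this property: for every $t\in\R^n$, any two points $x,x'$ of the fibre $B_t=\{x:(x,t)\in B\}$ are joined in $B_t$ by an arc of length at most $M|x-x'|$.

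\begin{lemma}\label{alg}
For every $m$ there are $n_0$ and $c_0\in(0,1]$, depending on $d$ and $m$ only, with the following property. If $P:\R^d\to\R^d$ is a polynomial map of degree at most $m$, then $\{z:\ell(\nabla P(z))\ge1\}$ is the union of $n_0$ sets, on each of which
\[
|P(z)-P(z')|\ge c_0|z-z'| .
\]
\end{lemma}

\textbf{Proof}. We identify $P$ with the vector of its coefficients. By B\'ezout's theorem, the equation $P(z)=x$ has at most $m^d$ solutions with $\ell(\nabla P(z))\ge1$. Let $h_i(x,P)$ be the $i$-th of them in lexicographic order, when it exists. The function $h_i$ is semialgebraic, so its domain is a finite union of semialgebraic sets on which it is continuous. We split these further by the theorem above, with $P$ as the parameter. We obtain finitely many pairs $(i,B)$, which do not depend on $P$, such that the sets $h_i(B_P,P)$ cover $\{\ell(\nabla P)\ge1\}$.

Fix $i,B,P$ and write $h=h_i(\cdot,P)$. This map is continuous on $B_P$ and $P\circ h$ is the identity. So near each point of $B_P$ it coincides with a local inverse of $P$, whose derivative at that point has norm at most $1$. Hence $h$ is locally $2$-Lipschitz on $B_P$. Following an arc from $x$ to $x'$ we get $|h(x)-h(x')|\le2M|x-x'|$. The lemma holds with $c_0=1/(2M)$. $\square$

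What matters in Lemma \ref{alg} is that nothing depends on the size of the coefficients of $P$. This is the reason for the small exponent in the next bound.

\begin{theorem}\label{count}
For every $\eta>0$ and $x\in\R^d$,
\[
\#\{\theta\in S:\ f(\theta)=x,\ \ell(\nabla f(\theta))\ge\eta\}\le C_{d,s,p}\Big(1+\frac{\|f\|_{H^{1+s,p}}}\eta\Big)^{d/s}.
\]
\end{theorem}

\textbf{Proof}. We use finitely many charts and divide $f$ by a constant multiple of $\eta$. It is then enough to take $f\in H^{1+s,p}(\R^d;\R^d)$, of norm $R$, and to show that $f=x$ has at most $C(1+R)^{d/s}$ solutions in $[0,1]^d$ with $\ell(\nabla f)\ge1$.

Fix an integer $m>1+s$. Let $\cQ_j$ be the family of closed dyadic subcubes of $[0,1]^d$ of side $2^{-j}$. Put $e(Q)=\inf_P\sup_Q|\nabla(f-P)|$, where $P$ runs over the polynomial maps of degree less than $m$. We claim that
\begin{equation}\label{app}
\Big(\sum_{Q\in\cQ_j}e(Q)^p\Big)^{1/p}\le CR\,2^{-j\gamma}.
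\end{equation}
The Littlewood--Paley decomposition $f=\sum_{k\ge0}f_k$ converges in $C^1$ and satisfies $\|\nabla^nf_k\|_{L^p}\le C_nR\,2^{k(n-1-s)}$ for all $n$. On a cube $Q\in\cQ_j$ we have the Sobolev inequality $\sup_Q|h|^p\le C2^{jd}\sum_{i\le d}2^{-jip}\int_Q|\nabla^ih|^p$. Therefore
\begin{equation}\label{PP}
\Big(\sum_{Q\in\cQ_j}\sup_Q|\nabla^nf_k|^p\Big)^{1/p}\le CR\,2^{jd/p}\,2^{k(n-1-s)}\qquad\mbox{for }k\le j .
\end{equation}
If $k\ge j$ we approximate $f_k$ by $0$. By (\ref{PP}) with $n=1$ on the finer family $\cQ_k$, its contribution to (\ref{app}) is at most $CR2^{-k\gamma}$. If $k<j$ we approximate $f_k$ on $Q$ by a Taylor polynomial of degree $m-1$. The error on the gradient is at most $C2^{-j(m-1)}\sup_Q|\nabla^mf_k|$, so by (\ref{PP}) the contribution is at most $CR2^{-j\gamma}2^{(k-j)(m-1-s)}$. Summing over $k$ gives (\ref{app}).

Call $Q$ bad if $e(Q)\ge c_0/4$, and good otherwise. By (\ref{app}) the total number of bad cubes is at most
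\[
\sum_{j\ge0}\min\big(2^{jd},\ CR^p2^{-j(sp-d)}\big)\le C(1+R)^{d/s},
\]
as one sees by splitting the sum where $2^{js}$ reaches $1+R$. Starting from $[0,1]^d$ and subdividing every bad cube that we meet, we cover $[0,1]^d$ by at most $C(1+R)^{d/s}$ good cubes.

On a good cube choose $P$ with $|\nabla(f-P)|\le c_0/4$. The solutions that we count lie in $\{\ell(\nabla P)\ge1/2\}$. By Lemma \ref{alg} applied to $2P$, the part of the cube in this set is a union of $n_0$ pieces on which
\[
|f(z)-f(z')|\ge(c_0/2-c_0/4)|z-z'| .
\]
Each piece contains at most one solution. $\square$

\subsection{Regularity of the sums}

We fix $\alpha\le\beta<\gamma$ and set $b=\min(1,\beta)$. In order to localize with respect to $J$ we use a smooth function $\zeta:(0,\infty)\to[0,1]$ such that $t^k\zeta^{(k)}(t)$ is bounded for each $k$, and which vanishes for $t>\Delta$. The choice $\zeta=1$, $\Delta=\infty$ is allowed. The constants below depend only on $d,s,p,\alpha,\beta,\chi$ and these bounds.

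\begin{proposition}\label{sum}
Let $\eta\in(0,1]$ and $\delta>0$. Suppose that $\lambda\ge\eta$ and $J\ge\delta$ on the set $\Sigma=\{w\,\zeta(J)\ne0\}$. Put
\[
r=(\eta/A)^{1/b},\qquad N=\min\Big\{(A/\eta)^{d/s},\ r^{-d}\,\big|\{J\le2\Delta\}\big|\Big\}.
\]
Then, for $g\in C^\alpha(S)$, the function $K=K_{\zeta(J)g}$ satisfies
\[
\|K\|_\infty\le CN\delta^{-1}\|g\|_{C^\alpha},\qquad
\|K\|_{C^\alpha}\le CN\delta^{-1}(\eta r)^{-\alpha}\|g\|_{C^\alpha}.
\]
\end{proposition}

\textbf{Proof}. \emph{Step 1: one branch.} Let $a\in\Sigma$ and let $\varepsilon\in(0,1)$ be a small constant. We identify the tangent space at $a$ with $\R^d$. On its unit ball $B_1$ we put $e(z)=\exp_a(\varepsilon rz)$ and
\[
\tilde f=(\varepsilon r)^{-1}\nabla f(a)^{-1}\big(f\circ e-f(a)\big),\quad
\tilde u=\sigma(a)^{-1/2}u\circ e,\quad
\tilde v=\sigma(a)^{-1/2}(\nabla f)\circ e .
\]
We have $|\sigma(a)^{-1/2}|\le1/\eta$ in operator norm, and $|\nabla f(a)^{-1}|\le\sqrt{3d}/\eta$ by (\ref{comp}). So (\ref{emb}) gives, on $B_1$,
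\[
\|\nabla\tilde f-I\|_{C^\beta}+\|\tilde u-\tilde u(0)\|_{C^\beta}+\|\tilde v-\tilde v(0)\|_{C^\beta}\le C\eta^{-1}A(\varepsilon r)^b=C\varepsilon^b .
\]
At the origin $\tilde u\tilde u^*=I$ and $(3d)^{-1}I\le\tilde v\tilde v^*\le3dI$. We can therefore fix $\varepsilon$ so that:

\begin{itemize}
\item[$i)$] $|\nabla\tilde f-I|\le1/2$. Hence $\tilde f$ is injective, its inverse maps $B_{1/4}$ into $B_{1/2}$, and $\|\tilde f^{-1}\|_{C^{1+\beta}(B_{1/4})}\le C$.
\item[$ii)$] The matrices $\tilde u\tilde u^*$, $\tilde v\tilde v^*$ and their inverses are bounded by $C$ in $C^\beta(B_1)$, and $1/2\le\det(\tilde u\tilde u^*)^{1/2}\le2$.
\end{itemize}

The trace $T$ does not change if $\sigma,\tau$ are replaced by $\tilde u\tilde u^*,\tilde v\tilde v^*$, and $J\circ e=J(a)\det(\tilde u\tilde u^*)^{1/2}$. So $ii)$ shows that $\psi=w\,\zeta(J)g$ satisfies
\begin{equation}\label{loc}
\|\psi\circ e\|_{C^\alpha(B_1)}\le C\delta^{-1}\|g\|_{C^\alpha},
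\end{equation}
and that
\begin{equation}\label{loc2}
\ell(\nabla f)\ge c\eta\quad\mbox{and}\quad J\le2\Delta\qquad\mbox{on }e(B_1).
\end{equation}
Put $\rho=\varepsilon\eta r/(16\sqrt{3d})$. On the ball of centre $f(a)$ and radius $4\rho$, the formula
\[
h_a(x)=e\circ\tilde f^{-1}\big((\varepsilon r)^{-1}\nabla f(a)^{-1}(x-f(a))\big)
\]
defines a continuous right inverse of $f$ with values in $e(B_{1/2})$. By $i)$ and (\ref{loc}), the function $y\mapsto\psi(h_a(\rho y))$ has $C^\alpha$ norm at most $C\delta^{-1}\|g\|_{C^\alpha}$.

\emph{Step 2: counting the branches.} Let $B$ be an open ball of centre $x_0$ and radius $2\rho$. For every $a\in\Sigma$ with $f(a)\in B$, the map $h_a$ is defined on $B$. We call its restriction to $B$ a branch. The set where two branches agree is closed in $B$. It is also open, by the injectivity in $i)$. So distinct branches differ at every point. Every point of $\Sigma\cap f^{-1}(B)$ lies on a branch, and $\psi$ vanishes outside $\Sigma$. Consequently
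\[
K=\sum_h\psi\circ h\qquad\mbox{on }B,
\]
where $h$ runs over the distinct branches.

The points $h(x_0)$ are distinct solutions of $f=x_0$. By (\ref{loc2}) and Theorem \ref{count}, there are at most $C(A/\eta)^{d/s}$ of them. By $i)$, their mutual distances are at least $\varepsilon r/2$. So the caps of radius $\varepsilon r/4$ around them are disjoint, and by (\ref{loc2}) these caps lie in $\{J\le2\Delta\}$. Altogether there are at most $CN$ branches.

Thus $y\mapsto K(\rho y)$ has $C^\alpha$ norm at most $CN\delta^{-1}\|g\|_{C^\alpha}$ on every ball of radius $2$, hence on $\R^d$. Both estimates follow by scaling. $\square$

\section{Wiener functionals restricted to a random sphere}\label{s3}

We realize the Wiener space as $\Omega=\R^{\mathbb N}$ with the standard Gaussian measure and $\cH=\ell^2$. Let $D$ be the Malliavin derivative and $L$ the Ornstein--Uhlenbeck operator, so that $\sigma_F=DF\,DF^*$. For a separable Hilbert space $V$, $\nu\ge0$ and $1<p<\infty$, the space $\D^{\nu,p}(V)$ is the completion of the $V$-valued polynomials for the norm $\|Y\|_{\nu,p}=\|(1-L)^{\nu/2}Y\|_{L^p}$.

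We use two standard facts. By Meyer's inequalities \cite{N,Sh}, $D$ is bounded from $\D^{\nu+1,p}(V)$ to $\D^{\nu,p}(\cH\otimes V)$, and for integer $\nu$ the norm is equivalent to the one defined by iterated derivatives. Moreover the imaginary powers of $1-L$ are bounded on $L^p$ \cite{St}, so for $0<\nu<m$ the space $\D^{\nu,p}$ is the complex interpolation space $[L^p,\D^{m,p}]_{\nu/m}$ \cite[1.15.3]{Tr}.

We work on $\Omega^{d+1}$, with coordinates $W_0,\dots,W_d$, and we write $W_v=\sum_iv_iW_i$ for $v\in\R^{d+1}$. Orthonormal vectors $v$ give independent copies of the noise.

\begin{lemma}\label{transfer}
The map which sends $Y$ to the random field $y(\theta)=Y(W_\theta)$ is bounded from $\D^{\nu,p}(V)$ to $L^p(\Omega^{d+1};H^{\nu,p}(S;V))$.
\end{lemma}

\textbf{Proof}. By interpolation and density, we may assume that $\nu=m$ is an integer and that $Y$ is a polynomial. Let $W,W'$ be independent copies of the noise, and let $I_j'$ be the multiple Wiener integral of order $j$ with respect to $W'$. For $|t|<\pi/2$,
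\[
Y(W\cos t+W'\sin t)=\sum_{j\ge0}\frac{\sin^jt}{j!}\,I_j'\Big(\big((\cos t)^{-L}D^jY\big)(W)\Big).
\]
Indeed, this is immediate for $Y=\exp(W(h)-|h|^2/2)$, and follows for polynomials by differentiating with respect to $h$.

Since $\log\cos t=O(t^2)$, the derivative of order $k\le m$ at $t=0$ is a linear combination, with universal coefficients, of the variables $I_j'(L^lD^jY(W))$ with $j+2l\le k$. We condition on $W$, use the equivalence of moments on a Wiener chaos, and then apply Meyer's inequalities. This bounds the $L^p$ norm of the derivative by $C\|Y\|_{m,p}$.

Now take $(W,W')=(W_\theta,W_v)$, where $v$ is a unit tangent vector at $\theta$. We have just bounded the derivatives of $y$ along the geodesics through $\theta$. By polarization we bound all partial derivatives of $y\circ\exp_\theta$ at the origin, up to order $m$, uniformly in $\theta$. Integration over $S$ ends the proof. $\square$

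From now on $F\in\D^{1+s,p}(\R^d)$ with $sp>d$, and $G\in\D^{\nu,\infty-}$ is real valued, with $\nu>0$. We apply Section \ref{s2} to
\[
f(\theta)=F(W_\theta),\qquad u(\theta)=DF(W_\theta),\qquad g(\theta)=G(W_\theta).
\]
We always take the continuous versions of these fields. Lemma \ref{transfer} gives
\begin{equation}\label{mom}
\|A-1\|_{L^p}\le C\|F\|_{1+s,p},\qquad \|g\|_{C^\alpha}\in L^{\infty-}\quad\mbox{for }\alpha<\nu .
\end{equation}
We denote by $\mu_{F,G}$ the measure $B\mapsto\E(G1_B(F))$ and by $p_{F,G}$ its density. Thus $p_F=p_{F,1}$, and $\E(G\mid F=x)=p_{F,G}(x)/p_F(x)$ on $\{p_F>0\}$.

\begin{proposition}\label{aver}
\textbf{A.} For every measurable $\Psi\ge0$,
\[
\E\int_S\Psi(f,u,g)\,w\,|\det\nabla f|\,d\theta=\E\big(\Psi(F,DF,G)1_{\{\det\sigma_F>0\}}\big).
\]
\textbf{B.} Suppose that $\det\sigma_F>0$ a.s. and that $\|K_g\|_{C^\alpha}$ is a.s. bounded by an integrable random variable. Then $\mu_{F,G}$ has the density
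\begin{equation}\label{rep2}
p_{F,G}(x)=\E K_g(x),
\end{equation}
and this function belongs to $C^\alpha(\R^d)$.
\end{proposition}

\textbf{Proof}. \textbf{A.} Fix $\theta$ and an orthonormal basis $v_1,\dots,v_d$ of the tangent space. Almost surely, $(f,u,g)(\theta)=(F,DF,G)(W_\theta)$, and $\partial_{v_j}f(\theta)$ is the Wiener integral of $DF(W_\theta)$ with respect to $W_{v_j}$. For polynomials this is the chain rule, and it extends by Lemma \ref{transfer} and the Sobolev embedding.

So, given $W_\theta$, the vectors $\partial_{v_j}f(\theta)$ are independent and centred Gaussian with covariance $\sigma(\theta)$. If $J(\theta)>0$ we may write $\nabla f(\theta)=\sigma(\theta)^{1/2}\Xi$ with $\Xi$ conditionally standard normal, and then
\[
w\,|\det\nabla f|=\chi\big(\tr(\Xi\Xi^*+(\Xi\Xi^*)^{-1})\big)|\det\Xi| .
\]
By (\ref{norm}), the conditional expectation of $w|\det\nabla f|$ is $|S|^{-1}1_{\{J(\theta)>0\}}$. It remains to integrate over $\theta$.

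\textbf{B.} For $\varphi\in C_c(\R^d)$, the area formula gives
\[
\int\varphi(x)K_g(x)\,dx=\int_S\varphi(f)\,g\,w\,|\det\nabla f|\,d\theta .
\]
As $K_g$ is continuous, this also shows that $K_g(x)$ is a random variable. Taking expectations and using \textbf{A}, we get $\int\varphi(x)\E K_g(x)\,dx=\E(\varphi(F)G)$. The regularity follows by dominated convergence. $\square$

\section{Densities of functionals on the Wiener space}\label{s4}

\subsection{The regularity threshold}

Recall that $\gamma=s-d/p$, and set
\[
\alpha_*=\min\big\{\gamma,\ (p-d/s)\min(1,\gamma)\big\}.
\]
This number is positive when $sp>d$. It equals $\gamma$ if $p\ge\max(s,1+d/s)$, and it tends to $p$ as $s\to\infty$.

\begin{theorem}\label{main}
Let $1<p<\infty$, $sp>d$, $F\in\D^{1+s,p}(\R^d)$ and $G\in\D^{\nu,\infty-}$ with $\nu>0$.

\textbf{A.} If $|\sigma_F^{-1}|\in L^{\infty-}$, then (\ref{rep2}) holds and $p_{F,G}\in C^\alpha(\R^d)$ for every $\alpha<\min(\alpha_*,\nu)$. In particular $p_F$ is bounded and belongs to $C^\alpha$ for every $\alpha<\alpha_*$.

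\textbf{B.} Under the same assumption, $\sup_x|K_g(x)|\in L^m$ for every $m<sp/d$.

\textbf{C.} If one only assumes that $(\det\sigma_F)^{-1}\in L^{\infty-}$, and if $sp>d^2$, then (\ref{rep2}) holds and $p_{F,G}\in C^\alpha(\R^d)$ for some $\alpha>0$.
\end{theorem}

\textbf{Proof}. \textbf{A} and \textbf{B.} Since $\alpha<\alpha_*$, we can choose $\beta\in[\alpha,\gamma)$ so that $b=\min(1,\beta)$ satisfies
\begin{equation}\label{choice}
d/s+\alpha/b<p .
\end{equation}
We first show that $\lambda_*=\min(1,\min_S\lambda)$ has negative moments of all orders. The function $\lambda$ is a $1$-Lipschitz function of $u$. By (\ref{emb}) it is H\"older continuous on $S$, with exponent $b$ and constant $CA$. So if $\min_S\lambda\le t\le1$, then $\lambda\le2t$ on a cap of measure at least $c(t/A)^{d/b}$. For $n>d/b$ this gives
\[
\lambda_*^{-(n-d/b)}\le1+C_nA^{d/b}\int_S\lambda^{-n}\,d\theta .
\]
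The last integral has finite expectation by assumption. Given $k$, we raise the inequality to the power $k/(n-d/b)$, which is as small as we wish for large $n$. By (\ref{mom}) and the Cauchy--Schwarz inequality, $\E\lambda_*^{-k}<\infty$.

Now apply Proposition \ref{sum} with $\zeta=1$, $\eta=\lambda_*$ and $\delta=\lambda_*^d$, using the first term in the definition of $N$:
\[
\|K_g\|_\infty\le C\lambda_*^{-C}A^{d/s}\|g\|_{C^\alpha},\qquad
\|K_g\|_{C^\alpha}\le C\lambda_*^{-C}A^{d/s+\alpha/b}\|g\|_{C^\alpha}.
\]
Here $A\in L^p$, and the other factors have all moments. The first bound proves \textbf{B}. The second is integrable by (\ref{choice}), so Proposition \ref{aver} proves \textbf{A}.

\textbf{C.} The function $J=|u^1\wedge\dots\wedge u^d|$ is H\"older continuous with constant $CA^d$. By the same argument, $J_*=\min(1,\min_SJ)$ has all negative moments. By (\ref{Jl}) we may take $\delta=J_*$ and $\eta=cJ_*A^{1-d}$. We obtain
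\[
\|K_g\|_{C^\alpha}\le CJ_*^{-C}A^{d^2/s+\alpha(d-1+d/b)}\|g\|_{C^\alpha},
\]
which is integrable for fixed $\beta$ and small $\alpha$. $\square$

\begin{remark}
By part \textbf{B}, $K_g(x)$ is an unbiased estimator of $p_{F,G}(x)$ with finite variance as soon as $sp>2d$. Its evaluation requires solving $d$ equations in $d$ unknowns. We do not study the numerical cost of that step.
\end{remark}

\begin{remark}
Here is an example in which high moments do not exist. Let $\mathcal M$ be the multiplicative chaos of the Dirichlet free field in the unit disc, with parameter $0<\kappa<\sqrt2$; see \cite{RV} for the properties used below. Take $F=(\mathcal M(\varphi_1),\dots,\mathcal M(\varphi_d))$, with $\varphi_i$ continuous, compactly supported and linearly independent. If $\Gamma$ is the covariance of the field, then for every $k$
\[
\|\mathcal M(\varphi_i)\|_{k,2}^2=\sum_n(1+n)^k\frac{\kappa^{2n}}{n!}\iint\varphi_i(x)\varphi_i(y)\Gamma(x,y)^n\,dx\,dy<\infty .
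\]
The derivative of $\mathcal M(\varphi)$ in the direction of a smooth bump $h\ge0$ is $\kappa\mathcal M(h\varphi)$. By compactness there are finitely many bumps $h_l$ such that, for each unit vector $\xi$, the function $\sum\xi_i\varphi_i$ has constant sign and modulus at least $c$ on the support of one of them. Hence $\ell(\sigma_F^{1/2})\ge c\min_l\mathcal M(h_l)$, and this variable has all negative moments. So $p_F\in C^\alpha$ for all $\alpha<2$ and every $d$, although the mass of a ball has no moment of order $4/\kappa^2$.
\end{remark}

\subsection{The non-degeneracy threshold}

\begin{theorem}\label{det}
Let $s\ge1$, $F\in\D^{1+s,\infty-}(\R^d)$ and $G\in\D^{\nu,\infty-}$ with $\nu>0$. Suppose that $(\det\sigma_F)^{-1}\in L^q$ for some $q>(d+1)/2$. Then (\ref{rep2}) holds, and $p_{F,G}\in C^\alpha(\R^d)$ for every
\[
\alpha<\min\Big(s,\ \nu,\ q-\frac{d+1}2\Big).
\]
\end{theorem}

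\textbf{Proof}. Since $s\ge1$, we can choose $p$ large and $\beta\in[\alpha,s-d/p)$ so that $b$ is as close to $1$ as we like. We do this in such a way that
\[
\kappa:=1+d/b+\alpha(1+1/b)<2q .
\]
By Lemma \ref{transfer} with larger exponents, $A\in L^{\infty-}$.

Take a smooth dyadic partition of unity $1=\sum_{j\ge0}\zeta_j$ on $(0,\infty)$. The support of $\zeta_j$ lies in $[2^{-j-1},\Delta_j]$, where $\Delta_0=\infty$ and $\Delta_j=2^{1-j}$ for $j\ge1$. The bounds on $t^k\zeta_j^{(k)}(t)$ do not depend on $j$. By (\ref{Jl}), Proposition \ref{sum} applies with $\delta=2^{-j-1}$ and $\eta=c2^{-j}A^{1-d}$. This time we use the second term in the definition of $N$:
\[
\|K_{\zeta_j(J)g}\|_{C^\alpha}\le CA^C\|g\|_{C^\alpha}\,2^{j\kappa}\,\big|\{J\le2\Delta_j\}\big| .
\]
The last factor is bounded by $|S|$, and its expectation is
\[
|S|\,\P(\det\sigma_F\le4\Delta_j^2)\le C2^{-2qj}.
\]
Choose $q'$ with $\kappa<2q'<2q$. By H\"older's inequality, the right-hand side has expectation at most $C2^{j(\kappa-2q')}$, which is summable. Applied with $G=1$, this shows that the sums defining $K_g$ converge absolutely. So $K_g=\sum_jK_{\zeta_j(J)g}$, and Proposition \ref{aver} ends the proof. $\square$

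Below the threshold the density may be unbounded. We control it by an inequality which needs no non-degeneracy at all, and which is a quantitative form of the criterion of Bouleau and Hirsch \cite{BH}.

\begin{theorem}\label{level}
Let $1<p<\infty$.

\textbf{A.} If $sp>d$ and $F\in\D^{1+s,p}(\R^d)$, then for every Borel set $B\subset\R^d$ and every $\eta>0$,
\[
\E\Big(\sqrt{\det\sigma_F}\ 1_{\{\sigma_F\ge\eta^2I\}}1_B(F)\Big)\le C_{d,s,p}\Big(1+\frac{\|F\|_{1+s,p}}\eta\Big)^{d/s}|B| .
\]
\textbf{B.} If $F\in\bigcap_k\D^{k,p}(\R^d)$ and $\E(\det\sigma_F)^{-q}<\infty$ for some $q>0$, then $F$ has a density, which belongs to $L^m(\R^d)$ for $1\le m<1+2q$.
\end{theorem}

\textbf{Proof}. \textbf{A.} By Proposition \ref{aver} and the area formula, the left-hand side equals
\[
\E\int_B\ \sum_{\theta:\,f(\theta)=x}(Jw)(\theta)\,1_{\{\lambda(\theta)\ge\eta\}}\,dx .
\]
Each term is at most $\|\chi\|_\infty$. By (\ref{comp}) it vanishes unless $\ell(\nabla f(\theta))\ge\eta/\sqrt{3d}$. We conclude by Theorem \ref{count} and (\ref{mom}), since $d/s<p$.

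\textbf{B.} Write $J_F=\sqrt{\det\sigma_F}$ and $\lambda_F=\ell(\sigma_F^{1/2})$. For $0<t\le1$ and $n>1$,
\[
\P(F\in B)\le\P(J_F<t)+\P(J_F\ge t,\ \lambda_F<t^n)+t^{-1}\E\big(J_F1_{\{\lambda_F\ge t^n\}}1_B(F)\big).
\]
The first term is at most $Ct^{2q}$. By (\ref{Jl}) the second is at most $\P(|DF|^{d-1}>t^{1-n})$, which is at most $Ct^{2q}$ if we fix $n$ large enough. Given $\varepsilon>0$, we apply \textbf{A} with $s$ so large that $nd/s\le\varepsilon$. The third term is then at most $Ct^{-1-\varepsilon}|B|$. Optimizing in $t$, we get
\[
\P(F\in B)\le C|B|^{2q/(1+2q+\varepsilon)} .
\]
So $F$ has a density. The choice $B=\{p_F>y\}$ gives $|B|\le Cy^{-(1+2q+\varepsilon)/(1+\varepsilon)}$, and $\varepsilon$ is arbitrary. $\square$

\subsection{The set where the density is positive}

We consider the hitting probability
\[
\pi_F(x)=\P\big(f(\theta)=x\mbox{ for some }\theta\in S\big).
\]
Its definition involves no derivative of $F$.

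\begin{theorem}\label{pos}
Let $1<p<\infty$, $sp>d$, $F\in\D^{1+s,p}(\R^d)$ and $|\sigma_F^{-1}|\in L^{\infty-}$. For every $m\in(1,sp/d)$ there are $c,C>0$ such that
\[
c\,\pi_F(x)^{1+d/p}\le p_F(x)\le C\,\pi_F(x)^{1-1/m}\qquad\mbox{for all }x\in\R^d .
\]
In particular $\{p_F>0\}=\{\pi_F>0\}$, and $p_F(x_n)\to0$ if and only if $\pi_F(x_n)\to0$.
\end{theorem}

\textbf{Proof}. Let $\Lambda$ be the event $\{x\in f(S)\}$. The variable $K_1(x)$ vanishes outside $\Lambda$. So the upper bound follows from Theorem \ref{main} and H\"older's inequality.

The map $f$ is Lipschitz with constant $CA$. On $\Lambda$, the set $\{|f-x|<\varepsilon\}$ therefore has measure at least $c(\varepsilon/A)^d$ for $\varepsilon\le1$. Taking expectations, we get
\[
|S|\,\P(|F-x|<\varepsilon)\ge c\varepsilon^d\,\E(1_\Lambda A^{-d}).
\]
Since $p_F$ is continuous, $p_F(x)\ge c\E(1_\Lambda A^{-d})$. The lower bound now follows from
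\[
\P(\Lambda)\le\big(\E(1_\Lambda A^{-d})\big)^{p/(p+d)}\big(\E A^p\big)^{d/(p+d)}.\qquad\square
\]

\begin{remark}
If $F\in\D^{1+s,\infty-}$, both exponents can be taken arbitrarily close to $1$. If $d=1$, the values of $f$ at two orthogonal points are independent copies of $F$. The intermediate value theorem gives $\pi_F(x)\ge\P(F\le x)\P(F\ge x)$, which yields a quantitative form of Fang's theorem. In any dimension, if $F(-W)=-F(W)$, the Borsuk--Ulam theorem gives $\pi_F(0)=1$, and so $p_F(0)>0$.
\end{remark}

\subsection{Optimality}

\begin{proposition}\label{opt}
Let $d\ge1$, $1<p<\infty$ and $s>0$.

\textbf{A.} If $sp\le d$, there is $F\in\D^{1+s,p}(\R^d)$ with $|\sigma_F^{-1}|\in L^{\infty-}$ whose density is unbounded.

\textbf{B.} If $sp>d$, there is $F\in\D^{1+s,p}(\R^d)$ with $\sigma_F\ge I$ whose density is in no $C^\alpha$ with $\alpha>s-d/p$.

\textbf{C.} Let $q_0=(d+1+k)/2$ with $k\ge0$ an integer. There is a polynomial $F$ with $(\det\sigma_F)^{-1}\in L^q$ for all $q<q_0$ whose density is in no $C^\alpha$ with $\alpha>q_0-(d+1)/2$. For $k=0$ the density can be taken unbounded.

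\textbf{D.} Let $q_0=1/(2k)$ with $k\ge1$ an integer. There is a polynomial $F$ with $(\det\sigma_F)^{-1}\in L^q$ for all $q<q_0$ whose density is not in $L^{1+2q_0}$.
\end{proposition}

\textbf{Proof}. Below, $X,Y,Z$ are independent standard Gaussian vectors.

Let $\phi$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $a_0\ge0$ and $\gamma\ge0$ put
\[
a(t)=a_0+\sum_{j\ge1}j^{-2}2^{-j\gamma}\big(1-\phi(2^jt)\big),\qquad \Phi(x)=a(|x|)\,x,\qquad F=\Phi(X),
\]
with $X$ of dimension $d$. By scaling, $\|X\phi(2^j|X|)\|_{\nu,p}\le C2^{j(\nu-1-d/p)}$ for integer $\nu\ge0$, and by interpolation for all $\nu\ge0$. Hence $F\in\D^{1+\gamma+d/p,p}$. At $|x|=t$, the symmetric matrix $\nabla\Phi(x)$ has the radial eigenvalue $a(t)+ta'(t)$, and its other eigenvalues equal $a(t)$. So $\sigma_F\ge a(|X|)^2I$.

\textbf{A.} Take $\gamma=a_0=0$; a similar logarithmic example in dimension one appears in \cite{Z}. Then $a(t)$ is comparable to $1/\log(1/t)$ as $t\to0$, so $|\sigma_F^{-1}|\in L^{\infty-}$. But $\P(|F|\le ta(t))\ge ct^d$ for small $t$, so the density is unbounded.

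\textbf{B.} Take $\gamma=s-d/p$ and $a_0=1$. Suppose that $p_F\in C^\alpha$ with $\gamma<\alpha<\gamma+1$. The product $p_F(\Phi)\det\nabla\Phi$ is the Gaussian density, and $\Phi$ is locally of class $C^{1+\beta}$ for all $\beta<\gamma$. So $\det\nabla\Phi$ is of class $C^\alpha$ near the origin. But $\det\nabla\Phi(x)-1$ is comparable to $|x|^\gamma/\log^2|x|$, which contradicts Taylor's formula along a ray.

\textbf{C.} Take $X,Y$ of dimension $d-1$, $Z$ of dimension $k+2$, and
\[
F=\big(X,\ \langle X,Y\rangle+|Z|^2\big).
\]
Then $\det\sigma_F=|X|^2+4|Z|^2$, which has negative moments of all orders $q<q_0$. As $x\to0$, the law of the last coordinate given $X=x$ tends to that of $|Z|^2$. So if $p_F$ is continuous, $p_F(0,y)$ is a positive multiple of $y^{k/2}e^{-y/2}1_{\{y>0\}}$. This function is in no $C^\alpha$ with $\alpha>k/2$. For $k=0$, replace $|Z|^2$ by $Z_1Z_2$. Then $\det\sigma_F=|X|^2+|Z|^2$. A bound on $p_F$ would give, in the same limit, a bound on the density of $Z_1Z_2$, which has a logarithmic singularity.

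\textbf{D.} Take $F=(X_1^{k+1},X_2,\dots,X_d)$. Then $\det\sigma_F=(k+1)^2X_1^{2k}$, and the density is of order $x_1^{-k/(k+1)}$ as $x_1\downarrow0$. $\square$

\begin{remark}
The dependence of $\alpha_*$ on the number of moments cannot be removed: with $p$ moments, no number of derivatives forces a smooth density. Take $d=1$, $p'>p$, and
\[
F=X+MX^3,\qquad M=\exp\big(Y^2/(2p')\big).
\]
Then $F\in\bigcap_k\D^{k,p}$ and $\sigma_F\ge1$. For $\xi>0$ and $a=3\xi M$, the classical formula for the Airy integral gives
\[
\E(e^{i\xi F}\mid M)=\sqrt{2\pi}\,a^{-1/3}\exp\Big(\frac\xi{2a}+\frac1{12a^2}\Big)\mathrm{Ai}\Big(a^{-1/3}\Big(\xi+\frac1{4a}\Big)\Big)>0 .
\]
For large $\xi$ this is at least $c/\xi$ on $\{\xi^2\le M\le4\xi^2\}$. Hence $\E e^{i\xi F}\ge c\,\xi^{-1-2p'}(\log\xi)^{-1/2}$. On the other hand, $p_F\in C^\alpha$ implies $\int\psi(\xi/R)\,\E e^{i\xi F}d\xi=O(R^{-\alpha})$ for $\psi\in C_c^\infty(1,2)$. So $\alpha\le2p'$.

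The best exponent for $\bigcap_k\D^{k,p}$ thus lies between $p$ and $2p$. We have not determined it. We also leave open the endpoint $q=(d+1)/2$ in Theorem \ref{det}, and the exact threshold when both the derivatives and $\sigma_F^{-1}$ have only finitely many moments.
\end{remark}

\end{document}
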